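# Approximating a Maximum Clique in a Ray Intersection Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ray intersection graph has a vertex for each of a set of half-lines in the plane, and an edge for each pair that meet. Finding a maximum clique in such a graph is NP-hard [Cabello, Cardinal and Langerman '13]. That proof starts from planar graphs and gives no hardness of approximation, and whether any such hardness holds has remained open. We obtain the following results.

- Maximum clique in ray intersection graphs is NP-hard to approximate within some constant factor, so it has no polynomial-time approximation scheme unless P = NP. The same holds for unit segments and for outer-segment graphs.
- The PCP theorem holds for *monotone* constraint systems, in which the variables are linearly ordered and all constraints lie along a constant number of increasing maps. The alphabet size and the gap are absolute constants.
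- Maximum independent set is NP-hard to approximate within some constant factor on graphs of maximum degree three that have a book embedding with three pages. The number of pages is best possible unless P = NP.

## 1 Introduction

The *intersection graph* of a set of geometric objects joins two objects whenever they have a common point. A *clique* is a set of pairwise adjacent vertices. We study the problem of finding a largest clique when the objects are *rays*, that is, closed half-lines in the plane.

For many kinds of objects a maximum clique can be found in polynomial time. Clark et al. [13] showed this for unit disks. Espenant, Keil and Mondal [17] improved the running time to $O(n^{2.5}\log n)$, and their algorithm has since been accelerated [28]. Polynomial-time algorithms are also known for disks with a fixed number of radii [19] and for polygons inscribed in a circle [21].

Hardness is usually proved by the *co-subdivision approach*. One takes a hard instance of maximum independent set, subdivides each edge an even number of times, and represents the complement of the result with the given objects. If every bounded-degree graph can be handled with a constant number of division vertices per edge, then hardness of approximation carries over. This has been done for ellipses and triangles [1], for grounded strings with one bend [20], and for unit disks together with axis-parallel rectangles [17], a class first shown to be hard in [10].

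Rays have resisted this treatment. Cabello, Cardinal and Langerman [12] proved that every *planar* graph has an even subdivision whose complement is a ray intersection graph. This gave NP-hardness for rays, and hence for segments, which answered a question of Kratochvíl and Nešetřil [22]. However, maximum independent set in planar graphs has a polynomial-time approximation scheme (PTAS) [4], so the reduction creates no gap. Espenant et al. [17] point out that no hardness of approximation is known for rays.

The difficulty is that rays come in a fixed order of slopes. When a bundle of nearly parallel rays stops short of another bundle, the disjoint pairs follow this order. We show that a small arrangement of bundles can realize three order-preserving matchings. But only $2^{O(n)}$ graphs on $n$ vertices have this form, so a typical cubic graph needs $\Omega(\log n)$ division vertices per edge to reach it, and the gap vanishes. The hard instances must therefore be order-preserving from the start.

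### Our Contribution

**Ray intersection graphs:** We prove that there is a constant $\gamma>0$ for which it is NP-hard to find a clique of at least $1-\gamma$ times the maximum size, even when the rays are given (Theorem 10). To our knowledge, this is the first hardness of approximation for the class.

**Monotone constraint systems:** The main ingredient is a PCP theorem whose constraint graph is a union of $O(1)$ increasing maps (Theorem 7). The closest earlier results that we know place PCPs on de Bruijn graphs [25, 14] and on high-dimensional expanders [5]. Routing through a de Bruijn graph of constant degree loses a logarithmic factor in the gap. We use no routing. We follow the composition scheme of [2, 3] and make every test invariant under a cyclic group. We then reduce degrees with the monotone expanders of Bourgain and Yehudayoff [11].

**Graphs with three pages:** We deduce that maximum independent set has no PTAS on 3-page graphs of maximum degree three, unless P = NP (Theorem 8). Graphs with two pages are planar and do have a PTAS. Graphs with three pages have bounded twin-width [8], so the theorem also applies to bounded-degree graphs of bounded twin-width. The existence of a PTAS for bounded twin-width was asked about in [9].

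## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$. The complement of a graph $G$ is $\overline G$, and $\alpha(G)$ is the size of a maximum independent set. Subdividing one edge twice increases $\alpha$ by exactly one [26]. A graph has *$p$ pages* if its vertices can be ordered and its edges split into $p$ classes so that no class contains edges $ac$ and $bd$ with $a<b<c<d$.

Products of ordered sets are ordered lexicographically. A *monotone map* is a strictly increasing partial map. A matching between two ordered sets is *monotone* if it is the graph of such a map. The *distance* between two functions on a finite set is the fraction of points where they differ.

We use two known theorems.

**Theorem 1** (Bourgain and Yehudayoff [11]). *There are constants $d_0$ and $c_0>0$ with the following property. For every $n$ one can construct in polynomial time monotone maps $\psi_1,\dots,\psi_{d_0}$ on $[n]$ such that $|\bigcup_i\psi_i(X)\setminus X|\ge c_0|X|$ whenever $|X|\le n/2$.*

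Bounded values of $n$ are covered by including the shifts by $\pm1$.

**Theorem 2** (low-degree test [2]; see also [18]). *There are constants $c_1,\delta_1>0$ with the following property. Let $\mathbb F$ be a finite field with $|\mathbb F|\ge c_1\Delta^3$, and let $f:\mathbb F^m\to\mathbb F$. Suppose that, for uniform $x,y\in\mathbb F^m$, the expected distance from $t\mapsto f(x+ty)$ to the nearest polynomial of degree at most $\Delta$ is at most $\delta\le\delta_1$. Then $f$ is within distance $2\delta$ of a polynomial of total degree at most $\Delta$.*

We also use two elementary facts. Distinct polynomials of degree at most $\Delta$ are at distance at least $1-\Delta/|\mathbb F|$. If $\mathbb H\subseteq\mathbb F$ is a subfield of size $h$, then a polynomial $\Phi$ vanishes on $\mathbb H^m$ if and only if $\Phi=\sum_{t=1}^m(x_t^h-x_t)\Psi_t$ for some $\Psi_t$ of degree at most $\deg\Phi$.

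## 3 Monotone Constraint Systems

A *$(d,k)$-system* $I$ consists of an ordered set $V$ of variables and monotone maps $\pi_1,\dots,\pi_d$ on $V$. Each variable takes a label in $\{0,1\}^k$. Whenever $\pi_i(v)$ is defined there is an *arc* $(v,\pi_i(v))$, possibly a loop. The arc carries a Boolean circuit of size at most $k$ that accepts or rejects the labels of its two ends.

Let $\operatorname{unsat}(I)$ be the least number of arcs violated by a labeling, divided by $|V|$. We may always increase $k$ by padding. Our aim is to show that a constant gap in $\operatorname{unsat}$ is NP-hard for constant $d$ and $k$.

### 3.1 Idea of the Construction

We start with one variable whose label is a whole truth assignment, and we shorten the labels in four rounds. Each round replaces every variable by a table that encodes its label and can be tested locally.

Arbitrary tests would destroy the order. We therefore index each table by a cyclic group and require that every rotation of a query pattern is again a query pattern. A rotation is the union of two monotone maps. Each query pattern gets its own copy of the table, and a monotone expander keeps the copies equal. The use of expanders to enforce equality is due to Papadimitriou and Yannakakis [24]. Dvir and Wigderson [16] used the fact that such replacement products preserve monotonicity.

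### 3.2 Cyclic Testers and Their Composition

A *cyclic tester* for $(d,k)$ has the following data, which depend only on $d$ and $k$:

- positive integers $N,R,Q$;
- an alphabet $\Gamma=\Gamma_0^\ell$, where $\ell\ge d+1$ and $|\Gamma_0|$ is a power of two;
- an encoding $E(a):\mathbb Z_N\to\Gamma_0$ of each $a\in\{0,1\}^k$;
- a relation "$g$ *represents* $a$" between functions $g:\mathbb Z_N\to\Gamma_0$ and strings $a\in\{0,1\}^k$.

A *table* is a function $T:\mathbb Z_N\to\Gamma$. We call its first $d+1$ coordinates $T_0,\dots,T_d$.

Let $P(a_0,\dots,a_d)$ be any conjunction of at most $d$ circuits of size at most $k$. For this $P$ the tester provides shifts $s(r,j)\in\mathbb Z_N$ and sets $\operatorname{Acc}(r,z)\subseteq\Gamma^Q$, for $r\in[R]$, $j\in[Q]$ and $z\in\mathbb Z_N$. The *view* $(r,z)$ of $T$ is the tuple $(T(z+s(r,j)))_{j\in[Q]}$. The *error* of $T$ is the average over $(r,z)$ of the distance from this view to $\operatorname{Acc}(r,z)$, where the distance to the empty set is 1.

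The tester has *soundness* $\varepsilon$ if the following hold for every $P$.

1. If $P(a_0,\dots,a_d)$ holds, then some table with $T_i=E(a_i)$ for all $i$ has error 0.
2. If $T$ has error at most $\varepsilon$, then $T_0,\dots,T_d$ represent strings $a_0,\dots,a_d$ that satisfy $P$.
3. If $g$ and $g'$ represent $a$ and $a'$ and are within distance $\varepsilon$, then $a=a'$.

**Lemma 3.** *Let $I$ be a $(d,k)$-system. Take a cyclic tester for $(d,k)$ with soundness $\varepsilon$, whose views have at most $k'$ bits and whose sets $\operatorname{Acc}(r,z)$ are given by circuits of size at most $k'$. Then one can construct, in time polynomial in its size, a $(d+2d_0+2,\,O(k'))$-system $I'$ with $2NRQ|V|$ variables. If $I$ is satisfiable then so is $I'$, and $\operatorname{unsat}(I')=\Omega(\varepsilon/d)\cdot\operatorname{unsat}(I)$.*

*Proof.* For $v\in V$, let $P_v(a_0,\dots,a_d)$ say that every arc $(v,\pi_i(v))$ accepts $(a_0,a_i)$. Let $s_v$ and $\operatorname{Acc}_v$ be the shifts and sets for $P_v$. The variables of $I'$ form the ordered product
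$$V\times\{\mathsf{tab},\mathsf{view}\}\times[R]\times[Q]\times\{0,\dots,N-1\}.$$
A $\mathsf{tab}$ variable carries an element of $\Gamma$, and a $\mathsf{view}$ variable carries an element of $\Gamma^Q$. Unused bits are ignored. There are four kinds of arcs.

- **(a)** $(v,\mathsf{tab},r,j,z)\to(v,\mathsf{tab},\psi(r,j),z)$, for each map $\psi$ of Theorem 1 on $[R]\times[Q]$. The labels must be equal.
- **(b)** $(v,\mathsf{view},r,j,z)\to(v,\mathsf{view},r,\psi(j),z)$, for each map $\psi$ of Theorem 1 on $[Q]$. The labels must be equal.
- **(c)** $(v,\mathsf{view},r,j,z)\to(v,\mathsf{tab},r,j,z+s_v(r,j)\bmod N)$. The first label must lie in $\operatorname{Acc}_v(r,z)$, and its $j$th entry must equal the second label.
- **(d)** $(v,\mathsf{tab},r,j,z)\to(\pi_i(v),\mathsf{tab},r,j,z)$. Coordinate $i$ of the first label must equal coordinate 0 of the second.

Kinds (a), (b) and (d) consist of $d_0$, $d_0$ and $d$ monotone maps. Kind (c) splits into two monotone maps, according to whether the sum wraps around.

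Suppose that $I$ has a satisfying labeling. For each $v$, take the table given by property 1 for the labels of $v,\pi_1(v),\dots,\pi_d(v)$, with an arbitrary string where $\pi_i(v)$ is undefined. Give $(v,\mathsf{tab},r,j,z)$ the entry $z$ of this table, and give $(v,\mathsf{view},r,j,z)$ its view $(r,z)$. This satisfies $I'$.

Conversely, suppose that a labeling of $I'$ violates $u\cdot2NRQ|V|$ arcs. A *cloud* is a set of the form $\{(v,\mathsf{tab},\cdot,\cdot,z)\}$ or $\{(v,\mathsf{view},r,\cdot,z)\}$. Choose a most frequent label in each cloud, and call it $T^v(z)$ or $w^v(r,z)$, respectively. Every other label occupies a set $X$ of at most half of the cloud, so at least $c_0|X|$ violated arcs leave $X$.

Call a variable of $I'$ *bad* if it is an end of a violated arc or differs from the chosen label of its cloud. The number of bad variables is at most $2+1/c_0$ times the number of violated arcs. Call $v\in V$ *good* if at most $\varepsilon NRQ/2$ of its variables are bad. All but $O(u/\varepsilon)|V|$ elements of $V$ are good.

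Let $v$ be good. The arcs of kind (c) at $v$ form a matching. Hence, for all but an $\varepsilon/2$ fraction of the triples $(r,j,z)$, we have $w^v(r,z)\in\operatorname{Acc}_v(r,z)$ and its $j$th entry is $T^v(z+s_v(r,j))$. So $T^v$ has error at most $\varepsilon$. By property 2 it represents strings $a^v_0,\dots,a^v_d$ that satisfy $P_v$. We label $v$ with $a^v_0$, and we label the elements that are not good arbitrarily.

Suppose that $v$ and $v'=\pi_i(v)$ are both good. If $T^v_i(z)\ne T^{v'}_0(z)$, then all $RQ$ arcs of kind (d) for this $v$, $i$ and $z$ have a bad end. This happens for at most $\varepsilon N$ values of $z$. Property 3 gives $a^v_i=a^{v'}_0$, so the arc $(v,v')$ is satisfied. Each element of $V$ is an end of at most $2d$ arcs, and therefore $\operatorname{unsat}(I)=O(du/\varepsilon)$. ∎

### 3.3 A Tester of Polynomial Size

The first tester uses low-degree polynomials, and its cyclic group is the multiplicative group of a field. Traversing a low-degree extension by powers of a field element is an idea of Shaltiel and Umans [27]. The test for vanishing on a subcube follows Ben-Sasson and Sudan [7].

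**Lemma 4.** *For fixed $d$ and all large $k$ there is a cyclic tester with constant soundness, $NRQ=k^{O(1)}$ and $k'=(\log k)^{O(1)}$. It can be constructed in time $k^{O(1)}$.*

*Proof.* **The array.** We can evaluate $P$ in an array of bits with $w=O(dk)$ columns and $O(w^2)$ rows. The first row begins with $a_0,\dots,a_d$, and each later cell is a prescribed function of the three nearest cells in the row above. Swaps of adjacent cells bring the inputs of each gate together.

Read the array row by row. We obtain predicates $C_j$ on four bits such that $P(a_0,\dots,a_d)$ holds if and only if some bit string $b$ that begins with $a_0\cdots a_d$ satisfies
$$C_j(b_j,b_{j+1},b_{j+2},b_{j+w+1})\quad\text{for all }j.$$
The width $w$ and the length $M=k^{O(1)}$ depend only on $d$ and $k$. By adding trivial predicates, we may read the indices modulo any integer that is at least $M$.

**The fields.** Let $h$ be the least power of two with $h\ge\log_2M$. Let $m$ be the least integer with $h^m>M$ and $7\nmid m$. Then $2\le m\le h$ and $h^m\le Mh^2$. Put $q=h^7$ and $\Delta=5mh$. For large $k$ we have $q\ge c_1\Delta^3$ and $q>20\Delta$.

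Let $\mathbb K$ be the field of size $q^m$, and let $\mathbb H,\mathbb F,\mathbb K_0$ be its subfields of sizes $h,q,h^m$. Since $\gcd(7,m)=1$, a basis of $\mathbb K_0$ over $\mathbb H$ is also a basis of $\mathbb K$ over $\mathbb F$. Fixing one identifies $\mathbb K$ with $\mathbb F^m$ and $\mathbb K_0$ with $\mathbb H^m$. Multiplication by an element of $\mathbb K$ is $\mathbb F$-linear, so it does not increase degrees.

Let $\beta$ generate $\mathbb K_0^*$. We store position $j$ of the string at the point $\beta^j$. We identify $\mathbb Z_N$ with the cyclic group $\mathbb K^*$, so that shifts are multiplications.

**The table.** The *extension* of a function on $\mathbb H^m$ is the polynomial of degree less than $h$ in each variable that agrees with it. Let $\chi$ be the extension of the indicator of $\{\beta^0,\dots,\beta^{k-1}\}$. Let $\widehat C(x;y)$ be multilinear in $y\in\mathbb F^4$ and of degree less than $h$ in each coordinate of $x$. For $x\in\mathbb K_0$ and Boolean $y$, let it be 1 if $x=\beta^j$ and $C_j(y)$ is false, and 0 otherwise. Given $f,g_0,\dots,g_d:\mathbb K\to\mathbb F$, define
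$$\begin{aligned}
\Phi_1(x)&=f(x)^2-f(x),\\
\Phi_2(x)&=\widehat C\big(x;f(x),f(\beta x),f(\beta^2x),f(\beta^{w+1}x)\big),\\
\Phi_{3+i}(x)&=\chi(x)\big(g_i(x)-f(\beta^{ik}x)\big)\qquad(0\le i\le d).
\end{aligned}$$
If all of these vanish on $\mathbb K_0$, then the strings $a_i=(g_i(\beta^j))_{0\le j<k}$ are Boolean and satisfy $P$.

A table has coordinates $g_0,\dots,g_d$, $f$, and $\Psi_{\nu,t}$ for $\nu\in[d+3]$ and $t\in[m]$. Each takes values in $\Gamma_0=\mathbb F$. They are meant to satisfy
$$\Phi_\nu(x)=\sum_{t=1}^m(x_t^h-x_t)\Psi_{\nu,t}(x)\qquad\text{for all }\nu.\tag{1}$$
Checking (1) at $x$ reads the table only at the points $\lambda x$, where $\lambda$ runs over a list $\Lambda$ of $O(d)$ fixed powers of $\beta$.

Let $E(a)$ be the extension of the function that places the bits of $a$ at $\beta^0,\dots,\beta^{k-1}$ and is zero elsewhere. A function *represents* $a$ if it is within distance $1/8$ of a polynomial of degree at most $\Delta$ with these $k$ values. Property 3 follows from the distance between polynomials.

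**The views.** A pattern is a pair $r=(r_1,r_2)\in\mathbb K^2$. A position in a view is a vector $c=((c_\lambda)_{\lambda\in\Lambda},c',c'')\in\mathbb F^{|\Lambda|+2}$. In the view $(r,x)$, position $c$ reads the point
$$L_{r,x}(c)=x\Big(\sum_{\lambda\in\Lambda}c_\lambda\lambda+c'r_1+c''r_2\Big).$$
This is a shift of $x$ unless the bracket is zero. In that case we call the position *idle* and give it an arbitrary shift. A random position of a random view is idle with probability at most $2q^{-2}$.

A tuple lies in $\operatorname{Acc}(r,x)$ if two conditions hold:

- Its non-idle entries agree with a polynomial map of degree at most $\Delta$ in $c$.
- Equation (1) holds at $x$, with the entry at the unit vector for $\lambda$ used in place of $T(\lambda x)$.

The first condition is a linear system of size $q^{O(d)}=(\log k)^{O(1)}$. This gives the stated bounds.

For property 1, let $f$ be the extension of the array, with $f(0)=0$, and let $g_i=E(a_i)$. Every $\Phi_\nu$ has degree at most $\Delta$ and vanishes on $\mathbb H^m$, so suitable polynomials $\Psi_{\nu,t}$ exist.

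**Property 2.** Let $T$ have error at most $\varepsilon$, and define $T(0)$ arbitrarily. Put $\delta=\varepsilon+2q^{-2}$, which we may assume to be smaller than any required constant. Let $G_{r,x}$ be the polynomial map of a nearest accepted tuple, or the zero map if there is none. Then $G_{r,x}(c)\ne T(L_{r,x}(c))$ with probability at most $\delta$ over $r,x,c$.

Choose two uniform positions $c$ and $\tilde c$. With probability at least $1/2$, the vectors $(c',c'')$ and $(\tilde c',\tilde c'')$ are linearly independent. Conditioned on this event, the pair $(L_{r,x}(c),L_{r,x}(\tilde c))$ is uniform in $\mathbb K^2$. So on a uniformly random line, $T$ has expected distance at most $2\delta$ from a polynomial map of degree at most $\Delta$.

By Theorem 2, each $\mathbb F$-linear combination of the coordinates of $T$ is within distance $4\delta$ of a polynomial of degree at most $\Delta$. Since $12\delta<1-\Delta/q$, this polynomial is unique and depends linearly on the combination. Let $T^*$ be the map formed by the polynomials of the individual coordinates. At a point where $T\ne T^*$, a random combination detects the difference with probability at least $1/2$. Hence $T$ is within distance $8\delta$ of $T^*$.

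The point $L_{r,x}(c)$ is uniform whenever $(c',c'')\neq0$. So $G_{r,x}$ and $T^*\circ L_{r,x}$ have expected distance at most $10\delta$. Both have degree at most $\Delta$, so they are equal with probability at least $1-20\delta$. The set $\operatorname{Acc}(r,x)$ is empty with probability at most $\varepsilon$. It follows that $T^*$ satisfies (1) at half of the points of $\mathbb K^*$ or more.

Both sides of (1) are polynomials of degree at most $5\Delta<q/4$, so (1) holds identically for $T^*$. Thus every $\Phi_\nu$ of $T^*$ vanishes on $\mathbb K_0$, and $T_0,\dots,T_d$ represent strings that satisfy $P$. ∎

### 3.4 A Tester with a Constant Alphabet

In the last round we can afford tables of doubly exponential size. The usual tool is the long code [6], but its tests are not invariant under a cyclic group. We replace the Boolean cube by a product of cyclic groups of distinct prime orders, which is itself cyclic. The table then takes approximate values on a circle. The analysis starts with the familiar Fourier treatment of linearity testing [23].

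We write $\|y\|$ for the distance from $y$ to the nearest integer, and $e(y)=\exp(2\pi iy)$. We first record a simple fact.

**Remark 5.** *Let $n$ be an integer vector that is not a standard unit vector. Split its coordinates uniformly at random into two classes, with sums $n^0$ and $n^1$. Then $(n^0,n^1)\notin\{(1,0),(0,1)\}$ with probability at least $1/4$.*

*Proof.* If some entry has absolute value at least 2, then at most one of its two placements gives $n^0\in\{0,1\}$. If two entries are $\pm1$, then their placements give three values of $n^0$, each with probability at least $1/4$. Otherwise $n$ is zero or the negative of a unit vector, and $n^0+n^1\ne1$. ∎

**Lemma 6.** *For fixed $d$ there is a cyclic tester in which $\Gamma$, $Q$ and the soundness are constant, and $NR\le2^{O(K\log K)}$ for $K=2^{(d+1)k}$. It can be constructed in time $2^{O(K\log K)}$.*

*Proof.* Let $\tau$ be a sufficiently small absolute constant with $1/\tau$ a power of two. The constants hidden in $O(\tau)$ below are absolute. Let $\Omega$ be the set of all $K$ tuples $\omega=(\omega_0,\dots,\omega_d)$ of $k$-bit strings, and let $S\subseteq\Omega$ be the set of those that satisfy $P$.

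Choose distinct primes $p_\omega$ for $\omega\in\Omega$, larger than $K/\tau^2$ and bounded by a polynomial in $K$. The group
$$Z=\prod_{\omega\in\Omega}\big(\tfrac1{p_\omega}\mathbb Z/\mathbb Z\big)$$
is cyclic, and we identify it with $\mathbb Z_N$. Let $\lfloor y\rfloor_\omega$ denote $y$ rounded down to a multiple of $1/p_\omega$. For a $k$-bit string $a$, we abbreviate the coordinate $z_{(a,0,\dots,0)}$ to $z_a$.

A table has coordinates $g_0,\dots,g_d,f$ with values in $\Gamma_0=\tau\mathbb Z/\mathbb Z$. Let $E(a)(z)$ be $z_a$ rounded to the nearest multiple of $\tau$. A function $g$ *represents* $a$ if $\mathbb E_z\|g(z)-z_a-c\|\le1/20$ for some constant $c$. For $a\ne a'$ and any $c$ we have $\mathbb E_z\|z_a-z_{a'}-c\|\ge1/5$, which gives property 3 for small $\varepsilon$.

Write $\partial_xf(z)=f(z+x)-f(z)$, and write $y\approx y'$ if $\|y-y'\|\le3\tau$. A view at $z$ is accepted if it passes all of the following tests.

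- **Linearity.** For uniform $x,y\in Z$, check that $\partial_xf(z+y)\approx\partial_xf(z)$.
- **Support.** Choose the coordinates of $x$ independently. For $\omega\notin S$ let $x_\omega$ be uniform, and for $\omega\in S$ let it be uniform among the multiples of $1/p_\omega$ in $[0,\tau)$. Check that $\partial_xf(z)\approx0$.
- **Single coordinate.** Let $p$ be the least of the primes. Choose uniform $t_0,t_1\in\frac1p\mathbb Z/\mathbb Z$ and a uniform $b:\Omega\to\{0,1\}$, and put $x_\omega=\lfloor t_{b(\omega)}\rfloor_\omega$. Check that $\partial_xf(z)\approx t_0$ or $\partial_xf(z)\approx t_1$.
- **Projection,** for each $0\le i\le d$. Choose a uniform $x\in Z$ and put $x'_\omega=\lfloor x_{\omega_i}\rfloor_\omega$. Check that $\partial_xg_i(z)\approx\partial_{x'}f(z)$.

The pattern $r$ lists all the random choices. In the support test we draw both options for every $\omega$, so that $R$ does not depend on $P$. The tests read $Q=O(d)$ shifts of $z$.

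For $\omega\in S$, put $g_i=E(\omega_i)$ and let $f(z)$ be $z_\omega$ rounded to the nearest multiple of $\tau$. This table passes every test, which proves property 1.

For property 2, put $\varepsilon=\tau^2/Q$. A table with error at most $\varepsilon$ fails each test with probability at most $\tau^2$. We use the four tests in turn.

**Step 1 ($f$ is nearly affine).** Let $F=e(f)$. The characters of $Z$ are the functions $e(n\cdot z)$, where $n$ is an integer vector with $|n_\omega|<p_\omega/2$. The linearity test gives
$$\sum_n|\widehat F(n)|^4=\mathbb E\,e\big(\partial_xf(z+y)-\partial_xf(z)\big)\ge1-O(\tau^2).$$
Since $\sum_n|\widehat F(n)|^2=1$, some $n$ has $|\widehat F(n)|\ge1-O(\tau^2)$. For a suitable constant $c$ we then have $\mathbb E|F(z)-e(n\cdot z+c)|^2=O(\tau^2)$, and so $\mathbb E\|f(z)-n\cdot z-c\|=O(\tau)$. Hence, for every fixed $x$,
$$\mathbb E_z\|\partial_xf(z)-n\cdot x\|=O(\tau).\tag{2}$$

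**Step 2 ($n$ is small and supported on $S$).** By (2), the vector $x$ of the support test satisfies $\mathbb E\|n\cdot x\|=O(\tau)$. Thus $\prod_\omega|\mathbb E\,e(n_\omega x_\omega)|\ge1/2$. If $n_\omega\ne0$, then the factor for $\omega$ is zero when $\omega\notin S$. When $\omega\in S$ it is an average of a geometric progression, and it is at most $1/(2\tau|n_\omega|)$. So $n$ is supported on $S$, and $|n_\omega|\le1/\tau$ for all $\omega$.

**Step 3 ($n$ is a unit vector).** In the third test, let $n^0$ and $n^1$ be the sums of $n$ over the two classes of $b$. By Step 2 and the size of the primes, $n\cdot x$ is within $\tau$ of $n^0t_0+n^1t_1$. Therefore
$$\mathbb E\min_{i\in\{0,1\}}\|n^0t_0+n^1t_1-t_i\|=O(\tau).$$
Fix $b$ with $(n^0,n^1)\notin\{(1,0),(0,1)\}$. Both linear forms inside the norm are nonzero modulo $p$, because their coefficients are less than $p$ in absolute value. Each form is then uniform, and the minimum exceeds $1/10$ with probability at least $1/2$. So such a $b$ occurs with probability $O(\tau)<1/4$. By Remark 5, $n$ is the unit vector of some $\omega\in S$.

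**Step 4 ($g_i$ represents $\omega_i$).** The projection test and (2) give $\mathbb E\|g_i(z+x)-g_i(z)-x_{\omega_i}\|=O(\tau)$, for independent uniform $z$ and $x$. Fix a value of $z$ for which this bound holds, and let $y=z+x$. Then $\mathbb E_y\|g_i(y)-y_{\omega_i}-c_i\|=O(\tau)\le1/20$ for a constant $c_i$. ∎

We now combine the two testers. A formula of size $n$ is a $(1,O(n))$-system with one variable and one loop. Its value of $\operatorname{unsat}$ is 0 if the formula is satisfiable, and 1 otherwise.

Apply Lemma 3 three times with the tester of Lemma 4. The label length drops to $(\log n)^{O(1)}$, then to $(\log\log n)^{O(1)}$, and then to $(\log\log\log n)^{O(1)}$. Now $K=(\log n)^{o(1)}$, so a fourth application with the tester of Lemma 6 also takes polynomial time. Each of the four rounds adds a constant to $d$, preserves satisfiability, and loses a constant factor in $\operatorname{unsat}$.

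**Theorem 7.** *There are constants $d$, $k$ and $\gamma_0>0$ such that it is NP-hard to distinguish satisfiable $(d,k)$-systems from $(d,k)$-systems with $\operatorname{unsat}\ge\gamma_0$.*

## 4 Ray Intersection Graphs

We first turn a monotone system into a graph of maximum degree three that is built from three monotone matchings. We then represent the complement of an even subdivision of this graph with rays.

### 4.1 Independent Sets in Graphs with Three Pages

Take a system from Theorem 7, and form its usual conflict graph $G$. The vertices are the pairs $(v,a)$ for which the label $a$ satisfies all loops at $v$. Two vertices are adjacent if they have the same variable, or if their labels violate an arc between their variables. Let $n\le2^k|V|$ be the number of vertices.

If the system is satisfiable, then $\alpha(G)=|V|$. An independent set that misses $u$ variables extends to a labeling that violates at most $2du$ arcs. So if $\operatorname{unsat}\ge\gamma_0$, then $\alpha(G)\le(1-\gamma_0/2d)|V|$.

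Order the vertices lexicographically, and classify the edges by the map $\pi_i$ (or the identity) and the two labels. This partitions the edges into a constant number $t$ of monotone maps $\sigma_1,\dots,\sigma_t$ on $[n]$.

We reduce the number of maps to three, much as Dujmović, Sidiropoulos and Wood [15] do for expanders. Let $U=\{u_{i,v}\}$ and $W=\{w_{i,v}\}$ be two copies of the ordered set $[t]\times[n]$. We call their elements *nodes*. The following three matchings are monotone:
$$M_1=\{u_{i,v}w_{i,v}\},\qquad M_2=\{u_{i+1,v}w_{i,v}\},\qquad M_3=\{u_{i,v}w_{i,\sigma_i(v)}\}.$$
Let $H$ be their union, with every edge of $M_1$ and $M_2$ subdivided once. It has maximum degree three.

Each vertex $v$ of $G$ has become a path with $2t$ nodes and $2t-1$ division vertices, and $M_3$ joins two paths exactly when their vertices are adjacent in $G$. An independent set can take $2t$ vertices from a path only by taking all of its nodes. It can always take the $2t-1$ division vertices instead. Hence
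$$\alpha(H)=\alpha(G)+(2t-1)n.\tag{3}$$
The additive term is $O(|V|)$, so a constant gap remains.

Finally, list $U$ in increasing order and then $W$ in decreasing order. Put the division vertex of each edge of $M_1$ just before its end in $U$, and that of each edge of $M_2$ just after its end in $U$. The short edges so created cross nothing. The remaining edges of each $M_i$ are nested, so they fit on one page.

**Theorem 8.** *For some constant $\gamma>0$, it is NP-hard to approximate maximum independent set within a factor of $1-\gamma$ on graphs of maximum degree three with three pages, even when the embedding is given.*

### 4.2 Representing the Complement with Rays

Let $H'$ be obtained from $M_1\cup M_2\cup M_3$ by replacing the edges of the three matchings with paths of length 2, 4 and 5, respectively. This is an even subdivision of $H$, and
$$\alpha(H')=\alpha(H)+|M_2|+2|M_3|.\tag{4}$$

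Put $m=tn$. Number the nodes of $U$ in order as $1,\dots,m$, and those of $W$ in order as $-1,\dots,-m$. We call the node $u\in U$ by the name $D_u$, and the node $w\in W$ by the name $B^-_w$. The vertices on the path of an edge $e=uw$ are named as follows.

| Edge | Path in $H'$ |
|---|---|
| $e\in M_1$ | $D_u,\ A_e,\ B^-_w$ |
| $e\in M_2$ | $D_u,\ D'_u,\ C_e,\ B^+_w,\ B^-_w$ |
| $e\in M_3$ | $B^-_w,\ D_w,\ A_e,\ A'_e,\ B^-_u,\ D_u$ |

We assign a directed line to each vertex. The lines form four thin bundles $A$, $B$, $C$ and $D$, close to $y=x$, $y=0$, $y=-x$ and $x=1$. Let $\eta=m^{-c}$ for a large integer constant $c$. From now on, $O(\cdot)$ hides factors bounded by a fixed polynomial in $m$.

**The bundles $B$ and $D$.** For the vertices that occur in $H'$, take
$$B^+_i:\ y=\eta^2+\eta ix-\tfrac12\eta^4i^2,\qquad B^-_i:\ y=-\eta^2+\eta ix+\tfrac12\eta^4i^2,$$
$$D_i:\ x=1+\eta iy-\tfrac12\eta^2i^2.$$
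Let $D'_i$ be $D_i$ moved left by $\eta^6$. The lines $B^\pm_i$ point left, the lines $D_i$ point down, and the lines $D'_i$ point up.

**The bundle $A$.** Direct $M_1$ from $U$ to $W$, and $M_3$ from $W$ to $U$. By the choice of numbering, these arcs can be listed as $(i_1,j_1),(i_2,j_2),\dots$ with $i_1<i_2<\cdots$ and $j_1>j_2>\cdots$. Define linear functions by
$$\varphi_1(Y)=-j_1Y,\qquad\varphi_{s+1}(Y)=\varphi_s(Y)+(j_s-j_{s+1})\big(Y-i_s-\tfrac12\big).$$
Then $\varphi_s$ has slope $-j_s$, and its constant term is at most $2m(m+1)$ in absolute value. Consecutive differences show that
$$\varphi_s(Y)\ge\varphi_r(Y)+\tfrac14\qquad\text{whenever }r\ne s\text{ and }|Y-i_s|\le\tfrac14.\tag{5}$$
For the $s$th arc $e$, take
$$A_e:\ y=x-\eta^2+\eta^4\varphi_s\big((x-1)/\eta\big).$$
For $e\in M_3$, let $A'_e$ be $A_e$ moved down by $\eta^6$. All of these lines point right.

**The bundle $C$.** Apply the same construction to the arcs $(-u,-w)$, for $e=uw\in M_2$, and reflect the resulting lines in the $x$-axis. This gives the lines $C_e$, which point right. The reflection exchanges the equations of $B^-_{-i}$ and $B^+_i$, and those of $D_{-i}$ and $D_i$.

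The only parallel pairs are $B^-_wB^+_w$, $D_uD'_u$ and $A_eA'_e$, and they are edges of $H'$. We realize each remaining edge by making one of its ends the *target* of the other.

- The target of $B^-_i$ is $D_i$, if that vertex exists.
- The target of $D_i$ is $A_e$, where $e$ is the arc of $M_1\cup M_3$ with tail $i$.
- Let $e$ be an arc with head $j$. Then $B^-_j$ is the target of $A_e$ if $e\in M_1$, and of $A'_e$ if $e\in M_3$.
- For $e=uw\in M_2$, the target of $D'_u$ is $C_e$, and the target of $C_e$ is $B^+_w$.

No other line has a target.

**Lemma 9.** *A directed line that has a target crosses it strictly before it crosses any other line.*

*Proof.* We consider the four kinds of lines.

**Case 1 ($B^-_i$).** This line points left. It meets the other $B$-lines and all lines of $A$ and $C$ at $x=O(\eta)$. It meets the lines of the bundle $D$ earlier, at $x=1+O(\eta^2)$ and $y=\eta i+O(\eta^2)$. In this range of $y$, the line $D_j$ satisfies
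$$x=1+\tfrac12\eta^2\big(i^2-(j-i)^2\big)+O(\eta^3),$$
and $D'_j$ lies to its left. So $D_i$ is strictly the rightmost line of its bundle there, and it is crossed first.

**Case 2 ($D_i$).** This line points down. It meets the lines of $B$ and $D$ at $y=O(\eta)$, and those of $C$ at $y=-1+O(\eta)$. It meets the lines of $A$ earlier, at $y=1+O(\eta)$ and $(x-1)/\eta=i+O(\eta)$. By (5), the line $A_e$ for the arc with tail $i$ is strictly the highest of its bundle there, and it is crossed first.

**Case 3 ($A_e$ or $A'_e$, where $e$ has head $j$).** This line points right. It meets the lines of $A$ and $D$ at $x=1+O(\eta)$. It meets the lines of $C$ at $x=\eta^2+O(\eta^3)$, and the lines $B^+_l$ at $x=2\eta^2+O(\eta^3)$. It meets the lines $B^-_l$ earlier, from below, at $x=-\eta^3j+O(\eta^4)$. In this range of $x$, the line $B^-_l$ satisfies
$$y=-\eta^2+\tfrac12\eta^4\big((l-j)^2-j^2\big)+O(\eta^5).$$
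So $B^-_j$ is strictly the lowest of these lines there, and it is crossed first.

**Case 4 ($D'_u$ or $C_e$).** Reflection in the $x$-axis turns these into Cases 2 and 3. The displacement by $\eta^6$ is absorbed by the error terms. ∎

We now take a ray on each line, in the direction of that line. If the line has no target, the ray starts before all of its crossings. Otherwise it starts strictly between the crossing with the target and the next crossing.

By Lemma 9, two rays are disjoint exactly when their lines are parallel or one is the target of the other. These pairs are the edges of $H'$, so the intersection graph is $\overline{H'}$. All coordinates are rational numbers with $O(\log m)$ bits.

The largest clique of $\overline{H'}$ has size $\alpha(H')$. By (3) and (4), this is $\alpha(G)$ plus a known term that is at most a constant times $|V|$. So the gap of Section 4.1 survives.

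Cutting all rays to the same sufficiently large length does not change the graph. Neither does clipping them to a large disk, which gives an *outer-segment* representation: segments in a disk, each with one end on its boundary.

**Theorem 10.** *For some constant $\gamma>0$, it is NP-hard to approximate maximum clique within a factor of $1-\gamma$ in ray intersection graphs, even when the rays are given. The same holds for intersection graphs of unit segments and for outer-segment graphs.*

## 5 Conclusion and Directions for Future Work

We proved that maximum clique in ray intersection graphs has no PTAS unless P = NP. The proof rests on a PCP theorem for monotone constraint systems. It may be useful for other geometric problems whose known reductions start from planar graphs, because it suffices to realize three monotone matchings.

Our constant $\gamma$ is very small, and we have not estimated it. We also give no matching algorithm, and we do not know whether rays admit a constant-factor approximation in polynomial time. Finally, our construction uses rays that point left, right, up and down. It would be interesting to settle the case in which all directions lie in an open half-plane, which corresponds to segments grounded on a line.
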